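\documentclass[10pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{eucal}
\usepackage{hyperref}
\usepackage{microtype}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}

\newcommand{\unit}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcN}{\mathcal{N}}
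\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\colim}{colim}

\title{Tensor triangulated categories without models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large prime $p$ we construct a closed tensor triangulated category, compactly generated by its unit, whose underlying triangulated category has no model. It has a higher triangulation, satisfies May's axioms, and is enriched over the stable homotopy category. Its Balmer spectrum and its stable stems are those of the $p$-local sphere, except that the stem in degree $2p-3$ is cyclic of order $p^2$. Any given first-order property of enhanced tensor triangulated categories holds in these examples for almost all $p$. Over an arbitrary field we also construct an essentially small rigid tensor triangulated category, with a higher triangulation, which has no model.
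\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A triangulated category with a tensor product remembers a great deal. Balmer \cite{BaSpec} recovers a noetherian scheme from its perfect complexes and their tensor product, and hence recovers an enhancement as well. Hovey, Palmieri and Strickland \cite{HPS} develop much of stable homotopy theory from a triangulation, a tensor product and a set of dualizable generators. Steen and Stevenson \cite{SS} prove versions of Brown representability and of the Eilenberg--Watts theorem in which an enrichment over a tensor triangulated category does the work usually done by a model. They ask how much such structures determine, and suggest that they should be related to enhancements in the usual sense \cite[Section~1 and Remark~4.17]{SS}. The basic question here is whether a tensor triangulated category which is generated by dualizable objects must have a model at all.

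Without the tensor product the answer is known to be negative. The first examples are due to Muro, Schwede and Strickland \cite{MSS}, and the first ones over a field to Rizzardo and Van den Bergh \cite{RVdB}. Zhang \cite{Zhang} has recently given examples over every nonzero commutative ring which are filtered colimits of algebraic triangulated categories, and we refer to that paper for other recent work. These results leave the tensor question open. The free $\Z/4$-modules of \cite{MSS} do have an exact tensor product, but it violates the Koszul sign rule, since the suspension is the identity. One can adjoin a unit to the zero product on a category linear over a field, but then the original objects are not dualizable.

We show that the answer is negative even under the strongest hypotheses used in \cite{SS}, where the unit is a compact generator and there are distinguished $n$-triangles for all $n$. Write $\SH_{(p)}$ for the $p$-local stable homotopy category and $\bS$ for its unit.

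\begin{thm}[see Theorem~\ref{thm:main}]\label{thm:A}
For every sufficiently large prime $p$ there is a closed tensor $\infty$-triangulated category $\sfT_p$, compactly generated by its unit, such that neither $\sfT_p$ nor its subcategory of compact objects admits a fully faithful exact functor to the homotopy category of a stable $\infty$-category. One has
\[
\sfT_p(\Sigma^j\unit,\unit)\cong
\begin{cases}\Z/p^2 & \text{if } j=2p-3,\\ \pi_j\bS & \text{otherwise,}\end{cases}
\]
and there are coproduct preserving tensor exact functors $\D(\Zp)\to\sfT_p\to\SH_{(p)}$, the second of which induces a homeomorphism on Balmer spectra.

Any first-order statement which holds in all tensor triangulated categories with a monoidal model holds in $\sfT_p$ for all but finitely many $p$.
\end{thm}

In particular $\sfT_p$ is a connective monogenic stable homotopy category in the sense of \cite{HPS}. As far as we know it is the first such category shown to have no model. The theorem excludes all models, whether or not they carry a tensor product. Its last assertion applies to May's compatibility axioms \cite{May}, and shows that no finite list of further axioms of that kind would help. An enrichment does not help either: $\sfT_p$ is enriched, in the sense of \cite{SS}, over both $\SH$ and $\D(\Z)$ (Corollary~\ref{cor:enriched}).

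The obstruction in Theorem~\ref{thm:A} comes from torsion in the stable stems. Our second result concerns categories over a field, and uses a different obstruction.

\begin{thm}[see Theorem~\ref{thm:field}]\label{thm:B}
For every field $k$ there is an essentially small, idempotent complete, rigid, $k$-linear tensor $\infty$-triangulated category which is generated by its unit as a thick subcategory and has no model.
\end{thm}

Let us describe the sources of the arguments. Neeman \cite{Neeman} discovered that Moore spectra assemble into an exact functor from $\D(\Z[1/2])$ to the stable homotopy category with $2$ inverted. Informally, $\sfT_p$ is a fibre product of $\SH_{(p)}$ and $\D(\Zp)$ over the modules over a certain ring spectrum, where one of the two legs is built from such a functor. Gluing along a functor with no enhancement is also the strategy of \cite{RVdB}, although their semiorthogonal gluing does not produce a tensor product. The main work lies in making the fibre product tensor triangulated. We do this by realizing it as a partially defined localization of a category of filtered objects. The use of sparseness to compare topology with algebra in a range goes back to Franke \cite{Franke}, with filtered and monoidal versions in \cite{Pst,Barkan}, and the use of ultraproducts over the primes is inspired by \cite{BSS}. To exclude a model we use Schwede's theory of $p$-order \cite{SchP} and adapt his argument with Steenrod operations from \cite{SchRigid,SchN}. Theorem~\ref{thm:B} exploits higher derived limits over an uncountable directed set, as do \cite{CKN} and \cite{Zhang}.

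Section~\ref{sec:prelim} fixes terminology and records the results we quote. Theorem~\ref{thm:A} is proved in Section~\ref{sec:main}. Theorem~\ref{thm:B} is proved in Section~\ref{sec:field}, which can be read independently of Section~\ref{sec:main}.

\section{Preliminaries on higher triangles and models}\label{sec:prelim}

A \emph{tensor triangulated category} is a triangulated category with a symmetric monoidal structure which is exact in each variable and compatible with the suspension as in \cite[Definition~A.2.1]{HPS}. This includes the Koszul sign rule. It is \emph{closed} if it has an internal hom $[-,-]$ which is exact in each variable, and \emph{rigid} if all of its objects are dualizable. We grade homologically and write $\pi_jx=\Hom(\Sigma^j\unit,x)$.

We recall higher triangulations from \cite{Malt} and \cite[Section~5]{BaSep}. An \emph{$n$-triangle} $\Theta$ is a commutative diagram $(a_{ij})_{0\le i\le j\le n+1}$ with $a_{ii}=0=a_{0,n+1}$, together with an identification of its last column $a_{1,n+1}\to\cdots\to a_{n,n+1}$ with the suspension of its \emph{base} $a_{01}\to\cdots\to a_{0n}$. From $\Theta$ one forms its faces, its degeneracies, its rotation and its signed suspension. The entries and maps of these diagrams are obtained from those of $\Theta$ by composing, suspending and changing signs. Rotating $n+1$ times, or taking the signed suspension twice, amounts to applying $\Sigma^2$ to the whole diagram. An \emph{$\infty$-triangulation} specifies, for each $n$, a class of distinguished $n$-triangles such that:
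\begin{itemize}
\item[(T1)] every string of $n-1$ composable maps is the base of a distinguished $n$-triangle;
\item[(T2)] every morphism between the bases of two distinguished $n$-triangles extends to a morphism of $n$-triangles;
\item[(T3)] distinguished triangles are stable under isomorphisms, faces and degeneracies, and under rotation, signed suspension and their inverses.
\end{itemize}
The distinguished $2$-triangles then form a triangulation, and in a distinguished $n$-triangle $a_{ij}$ is a cone of $a_{0i}\to a_{0j}$. In a \emph{tensor $\infty$-triangulated category} one also requires each functor $x\otimes-$ to preserve distinguished $n$-triangles. The homotopy category of a stable $\infty$-category has a canonical $\infty$-triangulation, which is preserved by exact functors \cite[Section~13]{GS}.

\begin{defn}
A triangulated category \emph{has a model} if it admits a fully faithful exact functor to $\Ho\mcC$ for some stable $\infty$-category $\mcC$. A tensor triangulated category \emph{has a monoidal model} if it is equivalent, as such, to $\Ho\mcC$ for a stable symmetric monoidal $\infty$-category $\mcC$ whose tensor product is exact in each variable.
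\end{defn}

Algebraic triangulated categories and homotopy categories of stable model categories have models. Conversely, passing to ind-objects embeds an essentially small category with a model into the homotopy category of a stable model category. Such a category is therefore topological in the sense of \cite{SchP}.

Let $p$ be an odd prime and put $q=2p-2$. The $p$-local stable stems vanish in degrees strictly between $0$ and $q-1$ and in degree $q$, while $\pi_{q-1}\bS\cong\Z/p$ is generated by $\alpha_1$. In a topological triangulated category the stable stems act additively on every object $x$. In particular there is a morphism $\alpha_1\wedge x\colon\Sigma^{q-1}x\to x$, and it is killed by $p$.

Write $z/p$ for a cone of multiplication by $p$ on $z$. The \emph{$p$-order} of an object of a triangulated category is defined inductively. Every object has $p$-order at least $0$. An object $x$ has $p$-order at least $r\ge1$ if every morphism $z\to x$ extends to a morphism $z/p\to x$ whose cone has $p$-order at least $r-1$.

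\begin{thm}[{Schwede \cite{SchP}; see also \cite{SchSurvey}}]\label{thm:schwede}
Let $x$ be an object of a topological triangulated category. If $\alpha_1\wedge x$ is divisible by $p$, then $x/p$ has $p$-order at least $p-1$.
\end{thm}

We also need two classical facts from Toda's calculations. They can be read off from \cite[Section~4.4]{Ravenel} and are used in the same way in \cite{SchRigid,SchN}.
\begin{itemize}
\item[(S1)] There is a map $b\colon\Sigma^{pq-1}\bS\to\bS/p$, lifting $\beta_1$, such that the Steenrod operation $P^p$ is nonzero on $H^0(\cone(b);\Z/p)$.
\item[(S2)] For $2\le m\le p$ one has $\pi_{mpq-3}\bS=0=\pi_{mpq-2}\bS$, and hence $\pi_{mpq-2}(\bS/p)=0$.
\end{itemize}

\section{A stable homotopy category without a model}\label{sec:main}

A reflective localization of an enhanced category is again enhanced. Verifying that it is tensor triangulated, however, uses the reflection only on objects which are built from local ones in a few steps. We begin by turning this observation into a construction. We then produce a situation in which the reflection exists for roughly $p$ steps, and finally show that the resulting category has no model.

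\subsection{Partial localizations}

\begin{setup}\label{setup}
Let $U\colon\mcQ\to\mcQ'$ be a colimit preserving symmetric monoidal functor between presentably symmetric monoidal stable $\infty$-categories, and put $\sfQ=\Ho\mcQ$. A morphism of $\sfQ$ is a \emph{weak equivalence} if $U$ inverts it. Suppose we are given an integer $N\ge6$ and strictly full additive subcategories $\sfQ_0\subseteq\sfQ_1\subseteq\cdots$ and $\sfR\subseteq\sfQ_1$ of $\sfQ$ with the following properties.
\begin{itemize}
\item[(W1)] Each $\sfQ_c$ is closed under extensions, $\Sigma\sfQ_c\subseteq\sfQ_{c+1}$, and $\sfQ_c\otimes\sfQ_d\subseteq\sfQ_{c+d}$. The subcategory $\sfR$ contains $\unit$ and is closed under coproducts.
\item[(W2)] There is an invertible object $\ell$ with a weak equivalence $t\colon\Sigma\unit\to\ell$, such that tensoring with $\ell^{\pm1}$ preserves $\sfR$ and each $\sfQ_c$.
\item[(W3)] Each $x\in\sfQ_N$ admits a weak equivalence $\eta_x\colon x\to Lx$ with $Lx\in\sfR$.
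\item[(W4)] If $x\to x'$ is a weak equivalence in $\sfQ_N$ and $y\in\sfR$, then the map $\sfQ(x',y)\to\sfQ(x,y)$ is bijective.
\end{itemize}
\end{setup}

By (W3) and (W4), the assignment $L$ is left adjoint to the inclusion $\sfR\subseteq\sfQ_N$, and it inverts precisely the weak equivalences. We take $\eta_x$ to be the identity for $x\in\sfR$. For $x,y\in\sfR$ put
\[
\Sigma_\sfR x=L\Sigma x\qquad\text{and}\qquad x\otimes_\sfR y=L(x\otimes y).
\]
Weak equivalences are stable under suspensions and tensor products. Applying $L$ to $\Sigma\eta_x$ and to $\eta_x\otimes\eta_y$ therefore gives natural isomorphisms
\begin{equation}\label{eq:L}
L\Sigma x\cong\Sigma_\sfR Lx\qquad\text{and}\qquad L(x\otimes y)\cong Lx\otimes_\sfR Ly.
\end{equation}
The first holds for $x\in\sfQ_{N-1}$, and the second for $x\in\sfQ_c$ and $y\in\sfQ_d$ with $c+d\le N$.

A distinguished $n$-triangle $\Theta$ of $\sfQ$ with base in $\sfQ_c$ has all its entries in $\sfQ_{c+1}$, however large $n$ may be. For $c<N$ we thus obtain an $n$-triangle $L\Theta$ in $\sfR$. We call an $n$-triangle of $\sfR$ \emph{distinguished} if it is isomorphic to $L\Theta$ for some distinguished $\Theta$ with base in $\sfR$.

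\begin{lem}\label{lem:Lexact}
If $\Theta$ is a distinguished $n$-triangle of $\sfQ$ with base in $\sfQ_{N-1}$, then $L\Theta$ is distinguished.
\end{lem}
\begin{proof}
Apply $L$ to the base of $\Theta$ and complete the result to a distinguished $n$-triangle $\Theta'$ of $\sfQ$. The morphism of bases $\eta$ extends to a morphism $\Theta\to\Theta'$. Its image under $U$ is invertible on the base, hence on all entries by the five lemma. So $L\Theta\to L\Theta'$ is an isomorphism.
\end{proof}

\begin{prop}\label{prop:partial}
With these structures $\sfR$ is a tensor $\infty$-triangulated category with coproducts, and $\otimes_\sfR$ preserves coproducts. The functor $U\colon\sfR\to\Ho\mcQ'$ is conservative, tensor exact and coproduct preserving.
\end{prop}
\begin{proof}
For $x\in\sfR$ the weak equivalence $t\otimes x$ induces a natural isomorphism $\Sigma_\sfR x\cong\ell\otimes x$. Hence $\Sigma_\sfR$ is an autoequivalence. Since $U$ inverts $\eta$, its restriction to $\sfR$ commutes with suspensions and tensor products and preserves distinguished $n$-triangles. It is conservative by (W4) and the Yoneda lemma.

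Axioms (T1) and (T2) follow by applying $L$ to the same axioms in $\sfQ$. Since $U$ is conservative, a morphism of distinguished $n$-triangles in $\sfR$ is invertible as soon as it is invertible on the base. Thus a distinguished $n$-triangle is determined up to isomorphism by its base.

Let $\Theta$ be distinguished in $\sfQ$, with base in $\sfR$. Its faces, degeneracies, rotation and signed suspension are distinguished and have their bases in $\sfQ_2$. These operations commute with $L$ by \eqref{eq:L}. So, by Lemma~\ref{lem:Lexact}, they preserve the distinguished triangles of $\sfR$. To treat the inverse operations, let $\Xi$ be an $n$-triangle of $\sfR$ whose rotation or signed suspension is distinguished. Then $\Sigma_\sfR^2\Xi$ is distinguished. Choose a distinguished $\Xi'$ with the same base as $\Xi$. Then $\Sigma_\sfR^2\Xi'$ is distinguished and has the same base as $\Sigma_\sfR^2\Xi$. Hence these two are isomorphic, and so $\Xi\cong\Xi'$. This proves (T3).

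The monoidal structure is obtained as in Day's reflection theorem \cite{Day}. We transport the associativity, unit, symmetry and suspension constraints of $\sfQ$ along \eqref{eq:L}. Each coherence diagram for $\sfR$, including the sign rule, is then isomorphic to the image under $L$ of the corresponding diagram of $\sfQ$. This makes sense because the latter diagram lies in $\sfQ_6$. For $x\in\sfR$ and $\Theta$ as above, the $n$-triangle $x\otimes_\sfR L\Theta\cong L(x\otimes\Theta)$ is distinguished by Lemma~\ref{lem:Lexact}. Finally, coproducts in $\sfR$ are computed in $\sfQ$, and $\otimes_\sfR$ preserves them because $L$ is a left adjoint.
\end{proof}

Further axioms could be checked in the same manner, but there is a uniform way to handle them. By a \emph{first-order statement} we mean a sentence which quantifies over objects and morphisms, and is built from composition, addition, $\Sigma$, $\otimes$, $\unit$, the constraints and the predicate of being a distinguished triangle. Ultraproducts of large categories are formed in a larger universe.

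\begin{prop}\label{prop:ultra}
Consider a sequence of instances of Setup~\ref{setup}, indexed by $i$, with $N(i)\to\infty$. Let $\sfT(i)\subseteq\sfR(i)$ be strictly full tensor triangulated subcategories. Then every nonprincipal ultraproduct of the $\sfT(i)$ has a monoidal model. Consequently, a first-order statement which holds in all tensor triangulated categories with a monoidal model holds in $\sfT(i)$ for all but finitely many $i$.
\end{prop}
\begin{proof}
Fix a nonprincipal ultrafilter. The ultraproduct of the $\infty$-categories $\mcQ(i)$ is a filtered colimit of products, as in \cite[Section~3]{BSS}. It is therefore stable and symmetric monoidal with exact tensor product, and its homotopy category is the ultraproduct of the $\sfQ(i)$. Let $\mcW_+$ be the full subcategory of those $(x_i)$ for which there is a single $c$ with $x_i\in\sfQ_c(i)$ for almost all $i$, and put $\mcW=\bigcup_m\Sigma^{-m}\mcW_+$. By (W1), $\mcW$ is a stable symmetric monoidal subcategory. The kernel $\mcN\subseteq\mcW$ of the ultraproduct of the functors $U$ is a thick tensor ideal. By \cite[Theorems~I.3.3 and~I.3.6]{NS} the Verdier quotient $\Ho\mcW/\Ho\mcN$ has a monoidal model.

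Let $\sfR_\infty\subseteq\Ho\mcW_+$ be the ultraproduct of the $\sfR(i)$. We claim that the functor $\sfR_\infty\to\Ho\mcW/\Ho\mcN$ is an equivalence. As $N(i)\to\infty$, conditions (W3) and (W4) hold on all of $\mcW_+$. By (W2), each $x\in\mcW$ receives a weak equivalence
\[
\Sigma^m\ell^{-m}\otimes x\longrightarrow x
\]
whose source lies in $\mcW_+$ for large $m$. Together with (W3) this gives essential surjectivity. For $x,y\in\sfR_\infty$ the morphisms in the quotient are $\colim\Hom(x',y)$, taken over all weak equivalences $x'\to x$. Those with $x'\in\mcW_+$ are cofinal, and for them $\Hom(x,y)\to\Hom(x',y)$ is bijective by (W4). This proves the claim.

The maps $\eta$ become invertible in the quotient, and they make the equivalence symmetric monoidal and exact. So $\sfR_\infty$ has a monoidal model, and so does each of its full tensor triangulated subcategories. The last assertion follows from \L o\'s's theorem, since every infinite set of indices belongs to a nonprincipal ultrafilter.
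\end{proof}

\begin{rem}\label{rem:closed}
Suppose $\mcC$ is a monoidal model and $\Ho\mcC$ has internal homs. The evaluation map induces $\map(z,[x,y])\to\map(z\otimes x,y)$. This is bijective on $\pi_0$ for all $z$, and hence is an equivalence, as we may replace $z$ by its shifts. So $\mcC$ is closed, and $[-,-]$ is exact in both variables. Proposition~\ref{prop:ultra} therefore applies to the statement that internal homs, if they exist, are exact in both variables. It applies in the same way to May's axioms \cite{May}, in the form proved for monoidal models in \cite{GPS}, as these assert the existence of certain finite diagrams.
\end{rem}

\subsection{Filtered Moore spectra}

Fix a prime $p\ge11$ and put $q=2p-2$ and $N=p-4$. Let $\Sp$ be the $\infty$-category of $p$-local spectra. Let $\Fil$ be the $\infty$-category of diagrams
\[
Y=(\cdots\to Y^{v+1}\to Y^v\to Y^{v-1}\to\cdots)
\]
in $\Sp$, with Day convolution. The colimit functor $Y\mapsto|Y|$ is symmetric monoidal and left adjoint to the constant diagram functor. We write
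\[
hY=\Zp\otimes|Y|\in\D(\Zp).
\]
For $w\in\Z$ let $\ell^w$ be the filtered spectrum which is $\Sigma^w\bS$ in filtrations $v\le w$, with identity transition maps, and is zero in filtrations $v>w$. Then
\[
\ell^0=\unit,\qquad \ell^v\otimes\ell^w\simeq\ell^{v+w},\qquad \map(\ell^w,Y)\simeq\Sigma^{-w}Y^w.
\]
Put $\ell=\ell^1$. There is an evident map $t\colon\Sigma\unit\to\ell$, and $|t|$ is an equivalence.

Call a filtered spectrum \emph{free} if it is a coproduct of objects $\ell^w$, where $w$ may vary. Let $\sfF_c\subseteq\Ho\Fil$ be the closure under extensions of the objects $\Sigma^aP$ with $P$ free and $0\le a\le c$. If $Y\in\sfF_c$, then $Y^v$ is $v$-connective, and the cofibre of $Y^{v+1}\to Y^v$ has homology only in degrees $v,\dots,v+c$. Indeed, both properties hold for the generators and pass to extensions.

A \emph{Moore object} is a filtered spectrum isomorphic to
\[
\bigoplus_{w\in\Z}M(A_w)\otimes\ell^w,
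\]
where the $A_w$ are $\Zp$-modules and $M(A_w)$ denotes a Moore spectrum. The Moore objects form a full subcategory $\sfM$ of $\Ho\Fil$. We have $\sfM\subseteq\sfF_1$, since each $A_w$ has a free resolution of length one.

\begin{lem}\label{lem:moore}
Let $X\in\sfF_{q-2}$ and $Y\in\sfM$. Then $h$ induces a bijection $\Hom(X,Y)\to\Hom(hX,hY)$ and an injection $\Hom(X,\Sigma Y)\to\Hom(hX,\Sigma hY)$.
\end{lem}
\begin{proof}
By adjunction these maps are induced by the composite
\[
Y\longrightarrow\Zp\otimes Y\longrightarrow\mathrm{const}(hY).
\]
The fibre $Y'$ of the first map is $\tau_{\ge q-1}\bS\otimes Y$, so $(Y')^v$ is $(v+q-1)$-connective. For $a\le q-2$ and $i\ge0$ we get $\Hom(\Sigma^a\ell^v,\Sigma^iY')=\pi_{v+a-i}(Y')^v=0$. Hence $\Hom(X,\Sigma^iY')=0$ for $i\ge0$, and the first map induces bijections on $\Hom(X,-)$ and on $\Hom(X,\Sigma-)$.

We have $(\Zp\otimes Y)^v=\bigoplus_{w\ge v}\Sigma^wA_w=\tau_{\ge v}hY$. So the cofibre $Y''$ of the second map satisfies $(Y'')^v=\tau_{<v}hY$. It follows in the same way that $\Hom(X,\Sigma^iY'')=0$ for $i\le0$. The long exact sequence gives both assertions.
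\end{proof}

The spectra $|Y|$ need not be bounded below, so the next lemma requires more than the Hurewicz theorem.

\begin{lem}\label{lem:hurewicz}
If $C\in\sfF_{p-3}$ and $hC=0$, then $|C|=0$.
\end{lem}
\begin{proof}
Put $c=p-3$. For $i\ge v+c$ all the maps $H_iC^v\to H_iC^{v-1}\to\cdots$ are injective, by the bound on the homology of their cofibres. The colimit is zero, so $H_iC^v=0$ for such $i$. As $C^v$ is $v$-connective, it has a cell structure with cells in dimensions $v,\dots,v+c$. The dimension of a cell of $C^v$ then exceeds that of a cell of $C^{v-c-1}$ by a number between $1$ and $2c+1=2p-5$. The stable stems vanish in this range, so every map $C^v\to C^{v-c-1}$ is null. Hence $\pi_*|C|=0$.
\end{proof}

\begin{prop}\label{prop:fil}
The functor $|-|\colon\Fil\to\Sp$ and the subcategories $\sfF_c$ and $\sfM$ satisfy the conditions of Setup~\ref{setup} with $N=p-4$. For the resulting structure on $\sfM$, the functor $h\colon\sfM\to\D(\Zp)$ is a tensor exact equivalence.
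\end{prop}
\begin{proof}
Conditions (W1) and (W2) are clear. Every object of $\D(\Zp)$ is the sum of its shifted homology modules, and so has the form $hY$ with $Y\in\sfM$. Given $X\in\sfF_N$, Lemma~\ref{lem:moore} therefore provides a map $X\to Y$ to a Moore object which is inverted by $h$. Its cone lies in $\sfF_{p-3}$, so it is a weak equivalence by Lemma~\ref{lem:hurewicz}. This is (W3). If $C$ is the cone of a weak equivalence in $\sfF_N$ and $Y\in\sfM$, then $\Hom(C,Y)=0=\Hom(C,\Sigma Y)$ by Lemma~\ref{lem:moore}. This gives (W4).

On $\sfM$ the functor $h$ is essentially surjective, fully faithful by Lemma~\ref{lem:moore}, and tensor exact by Proposition~\ref{prop:partial}.
\end{proof}

\subsection{Changing one stable stem}

We next choose the ring spectrum over which to glue.

\begin{lem}\label{lem:E}
There is a connective $\mathbb{E}_\infty$-algebra $E$ in $\Sp$, with $\pi_0E=\Zp$, such that the fibre $F$ of the unit $\bS\to E$ has the following homotopy groups. They vanish below degree $q-1$, the group $\pi_{q-1}F$ is cyclic of order $p^2$, and $\pi_jF\to\pi_j\bS$ is an isomorphism for $j\ge q$.
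\end{lem}
\begin{proof}
Let $V=\Sigma^{q-1}\bS/p^2$ and extend $\alpha_1$ to a map $g\colon V\to\bS$. The homotopy groups of $\cone(g)$ in degrees at most $q$ are $\Zp$ in degree $0$ and $\ker(\Z/p^2\to\Z/p)$ in degree $q$. Form the pushout of $\mathbb{E}_\infty$-algebras $E'=\bS\otimes_{\Sym V}\bS$ along the maps induced by $g$ and by zero. Its standard filtration begins with $\bS\to\cone(g)$. The further layers are $(\Sigma V)^{\otimes r}_{h\Sigma_r}$ for $r\ge2$, and these are $2q$-connective. So the $\mathbb{E}_\infty$-algebra $E=\tau_{\le q}E'$ is equivalent to $\tau_{\le q}\cone(g)$ as a spectrum under $\bS$.

The cofibre sequence $V\to F\to\tau_{>q}\cone(g)$ shows that $\pi_jF\cong\pi_jV$ for $j\le q-1$. The assertion for $j\ge q$ holds because $E$ is $q$-truncated and $\pi_q\bS=0$.
\end{proof}

Form the fibre product of presentably symmetric monoidal stable $\infty$-categories
\[
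\mcQ=\Sp\times_{\Mod(E)}\Fil.
\]
Its objects are triples $(X,Y,\varphi)$ with $X\in\Sp$, $Y\in\Fil$ and $\varphi\colon E\otimes X\simeq E\otimes|Y|$ an equivalence of $E$-modules. Colimits and tensor products are computed componentwise. The mapping spectrum from $(X,Y,\varphi)$ to $(X',Y',\varphi')$ is
\begin{equation}\label{eq:maps}
\map(X,X')\times_{\map_E(E\otimes X,\,E\otimes X')}\map(Y,Y').
\end{equation}
Let $U\colon\mcQ\to\Sp$ be the first projection. Let $\sfQ_c$ consist of the triples with $Y\in\sfF_c$, and let $\sfR$ consist of those with $Y\in\sfM$. There is a colimit preserving symmetric monoidal functor
\[
\iota\colon\Fil\longrightarrow\mcQ,\qquad Y\longmapsto(|Y|,Y,\mathrm{id}).
\]

\begin{lem}\label{lem:glue}
These data satisfy the conditions of Setup~\ref{setup} with $N=p-4$.
\end{lem}
\begin{proof}
Condition (W1) is inherited from $\Fil$, and for (W2) we use $\iota(\ell)$ and $\iota(t)$. Given $(X,Y,\varphi)\in\sfQ_N$, Proposition~\ref{prop:fil} provides $\eta\colon Y\to LY$ with $LY\in\sfM$ and $|\eta|$ an equivalence. Then
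\[
(\mathrm{id},\eta)\colon(X,Y,\varphi)\longrightarrow\big(X,LY,(E\otimes|\eta|)\varphi\big)
\]
is as required in (W3).

The cone of a weak equivalence in $\sfQ_N$ has the form $(0,C,\psi)$ with $C\in\sfF_{N+1}$. Thus $E\otimes|C|=0$, and base change along $E\to\pi_0E$ gives $hC=0$. By \eqref{eq:maps}, the mapping spectrum from this cone to $(X',Y',\varphi')\in\sfR$ is $\map(C,Y')$. Its homotopy groups in degrees $0$ and $-1$ vanish by Lemma~\ref{lem:moore}. This proves (W4).
\end{proof}

So $\sfR$ is a tensor $\infty$-triangulated category. From now on $\Sigma$ and $\otimes$, when applied to objects of $\sfR$, mean $\Sigma_\sfR$ and $\otimes_\sfR$.

\begin{defn}
The category $\sfT_p$ is the localizing subcategory of $\sfR$ generated by $\unit$.
\end{defn}

\begin{lem}\label{lem:stems}
The category $\sfT_p$ is a tensor $\infty$-triangulated category which is compactly generated by its unit. The map $U\colon\pi_j\unit\to\pi_j\bS$ is an isomorphism for $j\ne q-1$, and $\pi_{q-1}\unit\cong\Z/p^2$.
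\end{lem}
\begin{proof}
The tensor product of $\sfR$ is exact and preserves coproducts, so $\sfT_p$ is closed under it. The unit is compact in $\mcQ$ by \eqref{eq:maps}, and coproducts in $\sfT_p$ are those of $\mcQ$. This proves the first assertion.

In $\sfR$ we have $\Sigma^j\unit\cong\iota(\ell^j)$. For $j>0$ the spectrum $\map(\ell^j,\ell^0)$ is zero, so \eqref{eq:maps} identifies the map in question with $\pi_jF\to\pi_j\bS$. For $j\le0$ it identifies it with the map on $\pi_j$ induced by the projection $\bS\times_E\bS\to\bS$, whose fibre is $F$. Now apply Lemma~\ref{lem:E}.
\end{proof}

\subsection{The obstruction to a model}

No element of order $p$ in $\pi_{q-1}\unit$ maps to $\alpha_1$ under $U$. We show that this is incompatible with a model. The proof transplants Schwede's computation of the $p$-order of $\bS/p$ \cite{SchN} along $U$.

\begin{prop}\label{prop:obstruction}
The category $\sfT_p^c$ of compact objects has no model.
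\end{prop}
\begin{proof}
Suppose it has one. Then $\alpha_1\wedge\unit$ is an element of $\Z/p^2$ which is killed by $p$, and so it is divisible by $p$. By Theorem~\ref{thm:schwede} the object $x_0=\unit/p$ has $p$-order at least $p-1$ in $\sfT_p^c$.

We use cohomology with coefficients in $\Z/p$. Put $x_{-1}=0$. For $0\le j\le p-1$ we construct compact objects $x_j$ such that:
\begin{itemize}
\item[(a)] there is a distinguished triangle $x_{j-1}\to x_j\to\Sigma^{jpq}\unit/p\to\Sigma x_{j-1}$;
\item[(b)] the operation $(P^p)^j$ is nonzero on $H^0(Ux_j)$;
\item[(c)] the $p$-order of $x_j$ is at least $p-1-j$.
\end{itemize}
These hold for $j=0$. Suppose $x_0,\dots,x_j$ have been constructed, with $j\le p-1$. By (a), the cohomology of $Ux_j$ is one-dimensional in the degrees $ipq$ and $ipq+1$ for $0\le i\le j$, and zero otherwise.

Put $n=(j+1)pq-1$ and let $b$ be the map from (S1). The obstruction to lifting $\Sigma^{jpq}b$ along $Ux_j\to\Sigma^{jpq}\bS/p$ lies in $\pi_{n-1}(Ux_{j-1})$. By (a), this group is filtered by subquotients of the groups $\pi_{mpq-2}(\bS/p)$ with $2\le m\le j+1$, so it vanishes by (S2). Let $f_j\in\pi_n(Ux_j)$ be a lift. The induced map $\cone(f_j)\to\Sigma^{jpq}\cone(b)$ is an isomorphism on cohomology in degrees $jpq$ and $(j+1)pq$. From (S1) and (b) we conclude that
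\begin{equation}\label{eq:steenrod}
(P^p)^{j+1}\ \text{is nonzero on}\ H^0(\cone(f_j)).
\end{equation}

We claim that $f_j$ lifts to $\sfT_p$. Consider the objects $x$ for which $\pi_ix\to\pi_iUx$ is surjective for $i=n$ and injective for $i=n-1$. They are closed under extensions by the four lemmas. By Lemma~\ref{lem:stems} they include $\Sigma^d\unit$ for all $d\le jpq+1$, since then $n-1-d\ge pq-3>q-1$. So they include $x_j$, and $f_j=U\tilde f_j$ for some $\tilde f_j\colon\Sigma^n\unit\to x_j$.

If $j\le p-2$, then by (c) the map $\tilde f_j$ extends to a map $\Sigma^n\unit/p\to x_j$ whose cone $x_{j+1}$ has $p$-order at least $p-2-j$. This object satisfies (a) and (c). There is a map $\cone(f_j)\to Ux_{j+1}$ under $Ux_j$, so (b) follows from \eqref{eq:steenrod}. This completes the construction.

Now let $u$ generate $H^0(\cone(f_{p-1}))$. We have $(P^p)^pu\ne0$ by \eqref{eq:steenrod}, and $P^1u=0$ for degree reasons. Modulo the left ideal generated by $P^1$, the Adem relations give
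\[
P^pP^{ip}\equiv-\binom{(p-1)ip-1}{p}P^{(i+1)p}=(i+1)P^{(i+1)p}\qquad(i\ge1).
\]
Hence $(P^p)^pu=p!\,P^{p^2}u=0$, which is a contradiction.
\end{proof}

We can now assemble the main theorem.

\begin{thm}\label{thm:main}
For all sufficiently large primes $p$ the following hold.
\begin{enumerate}
\item The category $\sfT_p$ is a closed tensor $\infty$-triangulated category which is compactly generated by its unit and satisfies May's axioms.
\item One has $\pi_{2p-3}\unit\cong\Z/p^2$, and $\pi_j\unit\cong\pi_j\bS$ for all other $j$.
\item There are coproduct preserving tensor exact functors $\D(\Zp)\to\sfT_p$ and $U\colon\sfT_p\to\SH_{(p)}$. The latter is conservative and induces a homeomorphism $\Spc(\SH_{(p)}^c)\to\Spc(\sfT_p^c)$.
\item Neither $\sfT_p$ nor $\sfT_p^c$ has a model.
\end{enumerate}
Moreover, any first-order statement which holds in all tensor triangulated categories with a monoidal model holds in $\sfT_p$ for all but finitely many $p$.
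\end{thm}
\begin{proof}
The last assertion is Proposition~\ref{prop:ultra}, which applies because $N=p-4$ tends to infinity. By Lemma~\ref{lem:stems} and Brown representability, $\sfT_p$ has internal homs. So (1) follows from Remark~\ref{rem:closed}. In particular the compact objects of $\sfT_p$ are dualizable. Part (2) is Lemma~\ref{lem:stems}. Part (4) follows from Proposition~\ref{prop:obstruction}, since a model for $\sfT_p$ restricts to one for $\sfT_p^c$.

It remains to prove (3). The functor $\iota$ sends $\sfF_c$ to $\sfQ_c$ and $\sfM$ to $\sfR$, and it preserves weak equivalences. It therefore commutes with $L$ and induces a coproduct preserving tensor exact functor $\D(\Zp)\simeq\sfM\to\sfR$. This lands in $\sfT_p$ because $\D(\Zp)$ is generated by its unit.

The functor $U$ is conservative, tensor exact and coproduct preserving by Proposition~\ref{prop:partial}. Any such functor between rigidly-compactly generated tensor triangulated categories induces a surjection on Balmer spectra \cite{BCHS}. By Lemma~\ref{lem:stems} and a thick subcategory argument, for compact $x$ the map $\Hom(\Sigma^jx,x)\to\Hom(\Sigma^jUx,Ux)$ is bijective for $j\gg0$. If $Ux$ has type $n\ge1$, then it has a $v_n$-self map \cite{HS}. A high power of this map lifts to $x$, and $U$ sends the cone of the lift to a spectrum of type $n+1$. Starting from $\unit$ and $\unit/p$, we find spectra of every type in $U(\sfT_p^c)$. By the thick subcategory theorem \cite{HS}, the support of any finite $p$-local spectrum is thus the preimage of the support of an object of $\sfT_p^c$. These supports separate points and form a basis of closed sets. So the surjection on spectra is also an embedding.
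\end{proof}

This settles the corresponding question for enrichments.

\begin{cor}\label{cor:enriched}
Let $\sfS$ be $\SH$ or $\D(\Z)$. There is a copowered $\sfS$-category which satisfies all the conditions of \cite[Setup~3.1]{SS} and whose underlying compactly generated triangulated category has no model.
\end{cor}
\begin{proof}
Base change to $\D(\Zp)$, followed by the functor in Theorem~\ref{thm:main}(3), gives a coproduct preserving tensor exact functor $f^*\colon\sfS\to\sfT_p$. Let $f_*$ be its right adjoint. As in \cite[Lemma~4.4]{SS}, the objects $f_*[x,y]$ define an $\sfS$-enrichment of $\sfT_p$ with copowers $f^*s\otimes x$. The conditions to check are that $f_*[x,y]$ is exact in each variable, and that $f^*s\otimes x$ is compact when $s$ and $x$ are. The first follows from Theorem~\ref{thm:main}(1). The second holds because in both categories the compact objects form the thick subcategory generated by the unit.
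\end{proof}

\section{Rigid categories over a field}\label{sec:field}

We turn to Theorem~\ref{thm:B}. The plan is to find a directed system of commutative algebras which is coherent enough for their triangulated categories of perfect modules to have a colimit, but which is not fully coherent. The failure of coherence will be measured by a class in an $\Ext^4$, and we construct this class first.

\subsection{An extension class}

\begin{setup}
Let $k$ be a field. Choose an extension field $K$ of cardinality at least $\aleph_4$, and subsets $S_i\subseteq K^\times$ of cardinality $\aleph_i$ for $1\le i\le4$. Consider the $K[x_i]$-modules
\[
M_i=K[x_i]+\sum_{a\in S_i}K\cdot(x_i-a)^{-1}\subseteq K(x_i).
\]
Let $\varepsilon_i\colon M_i\to K$ be evaluation at zero. Let $\delta_i\in\Ext^1_{K[x_i]}(K,K[x_i])$ be the class of
\[
0\longrightarrow K[x_i]\xrightarrow{\ x_i\ }K[x_i]\longrightarrow K\longrightarrow0,
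\]
and put $v_i=\delta_i\varepsilon_i$. Finally, set
\[
R=K[x_1,x_2,x_3,x_4],\qquad\bar R=R/(x_1,x_2,x_3),\qquad M=M_1\otimes_K\cdots\otimes_KM_4.
\]
\end{setup}

The dependence of such $\Ext$ groups on cardinality is classical \cite{Osofsky}. A similar nonvanishing statement for products of classes of degree one appears in \cite{Aoki}. We give a direct proof of what we need.

\begin{lem}\label{lem:ext}
The external product $v_1\boxtimes\cdots\boxtimes v_4\in\Ext^4_R(M,R)$ is nonzero.
\end{lem}
\begin{proof}
Let $0\le r\le3$, and put $A=K[x_1,\dots,x_r]$ and $M'=M_1\otimes_K\cdots\otimes_KM_r$. We assume that $u=v_1\boxtimes\cdots\boxtimes v_r\in\Ext^r_A(M',A)$ is nonzero, and show that $u\boxtimes v_{r+1}$ is nonzero. The induction starts at $r=0$ with $u=1$. Write $x=x_{r+1}$.

If $u\boxtimes v_{r+1}=0$, then $u\boxtimes\varepsilon_{r+1}$ is the reduction modulo $x$ of a class in $\Ext^r_{A[x]}(M'\otimes_KM_{r+1},A[x])$. Restrict this class along $K[x]\subseteq M_{r+1}$ to obtain
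\[
w\in\Ext^r_{A[x]}(M'[x],A[x])=\Ext^r_A(M',A[x]).
\]
Its specialization at $x=0$ is $u$. For $a\in S_{r+1}$ the inclusion $K[x]\to M_{r+1}$ is divisible by $x-a$, so the specialization of $w$ at $x=a$ is zero.

Choose a free resolution $(P,\partial)$ of $M'$ over $A$, with bases of cardinality at most $\aleph_r$, and represent $w$ by a cocycle $f\colon P_r\to A[x]$. The coefficients of the matrix entries of $\partial$ and $f$ lie in a subfield $K_0\subseteq K$ of cardinality at most $\aleph_r$. Some $a\in S_{r+1}$ is therefore transcendental over $K_0$. Choose a $K_0$-linear map $\rho\colon K\to K_0$ with $\rho(1)=1$ and $\rho(a^i)=0$ for $i>0$. We know that $f|_{x=a}=g\partial$ for some $g\colon P_{r-1}\to A$. Applying $\rho$ to all coefficients in this matrix equation gives $f|_{x=0}=\rho(g)\partial$. Hence $u=0$, a contradiction.
\end{proof}

Consider the classes
\begin{align*}
\kappa&=\delta_1\boxtimes\delta_2\boxtimes\delta_3\boxtimes\mathrm{id}\in\Ext^3_R(\bar R,R),\\
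e&=\varepsilon_1\boxtimes\varepsilon_2\boxtimes\varepsilon_3\boxtimes v_4\in\Ext^1_R(M,\bar R).
\end{align*}
The lemma says that $\kappa e\ne0$. If we represent $e$ by an extension
\[
0\longrightarrow\bar R\longrightarrow G\longrightarrow M\longrightarrow0,
\]
this means that
\begin{equation}\label{eq:kappa}
\kappa\ \text{is not in the image of}\ \Ext^3_R(G,R)\longrightarrow\Ext^3_R(\bar R,R).
\end{equation}

\subsection{A colimit of perfect derived categories}

By partial fractions, $M_i$ is the union of the modules $K[x_i]\cdot\prod_{a\in I}(x_i-a)^{-1}$, where $I$ runs through the finite subsets of $S_i$. So $M$ is a directed union of free submodules $M_\lambda$ of rank one, indexed by a directed set $\Lambda$. Let $G_\lambda\subseteq G$ be the preimage of $M_\lambda$, and choose splittings $G_\lambda\cong\bar R\oplus M_\lambda$.

Let $Q=(R^3\to R^3\to R)$, in degrees $2,1,0$, be the Koszul complex on $x_1,x_2,x_3$ with its top term removed. Then
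\[
H_0Q=\bar R,\qquad H_1Q=0,\qquad H_2Q\cong R.
\]
Put $C_\lambda=Q\oplus M_\lambda$, so that $H_0C_\lambda\cong G_\lambda$. We regard $C_\lambda$ as an object under $Q$ in the derived $\infty$-category of $R$. The space of maps $C_\lambda\to C_\mu$ under $Q$ is the space of maps $M_\lambda\to C_\mu$. Its components correspond to the homomorphisms $G_\lambda\to G_\mu$ which are the identity on $\bar R$. Each component is simply connected, because $H_1C_\mu=0$. The inclusions $G_\lambda\subseteq G_\mu$ therefore determine a pseudofunctor $\lambda\mapsto C_\lambda$ from $\Lambda$ to the homotopy $2$-category of complexes under $Q$, that is, to the $2$-category obtained by replacing mapping spaces with their fundamental groupoids.

Form the trivial square-zero extensions
\[
B_\lambda=R\oplus\Sigma^{-6}C_\lambda
\]
as $\mathbb{E}_\infty$-algebras over $R$, and let $\Perf(B_\lambda)$ be the homotopy category of perfect $B_\lambda$-modules. The construction $C\mapsto\Perf(R\oplus\Sigma^{-6}C)$ is a functor from the derived $\infty$-category of $R$ to the $2$-category of $R$-linear tensor $\infty$-triangulated categories, structure preserving functors and compatible natural isomorphisms. It thus factors through the homotopy $2$-category, and we obtain a pseudofunctor $\lambda\mapsto\Perf(B_\lambda)$. Let
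\[
\sfK=\colim_{\lambda\in\Lambda}\Perf(B_\lambda)
\]
be its $2$-colimit. Every object of $\sfK$ comes from some $\Perf(B_\lambda)$, and the groups of morphisms are the colimits of those at the later stages. An $n$-triangle is distinguished if it is isomorphic to the image of a distinguished one.

\begin{thm}\label{thm:field}
The category $\sfK$ is an essentially small, idempotent complete, rigid, $k$-linear tensor $\infty$-triangulated category, generated by its unit as a thick subcategory. It has no model.
\end{thm}
\begin{proof}
Each $\Perf(B_\lambda)$ has the properties in the first sentence, and the transition functors preserve all the structure. Every finite commutative diagram in $\sfK$ comes from some stage, and each instance of the axioms concerns only such a diagram. So these properties pass to $\sfK$.

Let $j\colon\Perf(R)\to\sfK$ be base change. We have $\pi_i(jP)=\colim_\lambda H_i(P\otimes_RB_\lambda)$. In particular the nonzero homotopy groups of the unit are the $R$-modules
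\[
\pi_0\unit=R,\qquad\pi_{-4}\unit=H_2Q\cong R,\qquad\pi_{-6}\unit=G.
\]
If $P$ is a complex of finitely generated free modules in degrees $0,1,2$, then $P\otimes_R\Sigma^{-6}C_\lambda$ lies in degrees at most $-2$. For such $P$ we get
\begin{equation}\label{eq:gap}
\pi_i(jP)=H_iP\qquad\text{for all } i\ge-1.
\end{equation}
The inclusion $Q\to C_\lambda\to\Sigma^6B_\lambda$, for any fixed $\lambda$, is adjoint to a morphism
\[
\theta\colon jQ\longrightarrow\Sigma^6\unit
\]
in $\sfK$. It induces the inclusion $\bar R\to G$ on $\pi_0$ and an isomorphism on $\pi_2$.

Suppose now that $\sfK$ is a full triangulated subcategory of $\Ho\mcC$ for a stable $\infty$-category $\mcC$. The connective cover of the associative ring spectrum $\map_\mcC(\unit,\unit)$ is the discrete ring $R$. Restricting scalars to this cover, we obtain an exact functor
\[
\Gamma=\map_\mcC(\unit,-)\colon\sfK\longrightarrow\D(R),
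\]
with natural isomorphisms of $R$-modules $H_i\Gamma x\cong\pi_ix$.

Put $Q'=\tau_{\ge0}\Gamma jQ$. Apply $\Gamma j$ to the two triangles of the stupid filtration of $Q$. By \eqref{eq:gap} all the terms have vanishing $H_{-1}$, so the triangles remain distinguished after applying $\tau_{\ge0}$. Using \eqref{eq:gap} again, we see that $Q'$ is an iterated extension of $R$, $\Sigma R^3$ and $\Sigma^2R^3$. Hence $\Hom(Q',\Sigma^3R)=0$. The complex $Q'$ has the same homology as $Q$, so there is a Postnikov triangle
\[
\Sigma^2R\longrightarrow Q'\longrightarrow\bar R\xrightarrow{\ \kappa'\ }\Sigma^3R.
\]
Applying $\Hom(-,\Sigma^3R)$ shows that $\kappa'$ generates $\Ext^3_R(\bar R,R)$ as an $R$-module. In particular $\kappa$ is a multiple of $\kappa'$.

The complex $Z=\tau_{\le2}\Sigma^6\Gamma\unit$ has homology $G$ in degree $0$ and $R$ in degree $2$, and no other homology. The morphism $\Gamma\theta$ induces a map $Q'\to Z$ which is the inclusion $\bar R\to G$ on $H_0$ and an isomorphism on $H_2$. By naturality of Postnikov triangles, $\kappa'$ is the restriction of a class in $\Ext^3_R(G,R)$. The same then holds for $\kappa$, contradicting \eqref{eq:kappa}.
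\end{proof}

\begin{rem}
Our two constructions leave some cases open. The category $\sfK$ is uncountable and does not have infinite coproducts, while $\sfT_p$ is not linear over a field. We do not know whether a rigidly-compactly generated tensor triangulated category over a field must have a model. Also, although $\sfT_p$ is tensor $\infty$-triangulated and has no model for every $p\ge11$, we obtained the exactness of its internal hom and May's axioms from an ultraproduct. This gives no explicit bound on $p$ in Theorem~\ref{thm:main}.
\end{rem}

\end{document}
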